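\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\ad}{ad}
\newcommand{\bS}{\mathbf S}
\newcommand{\bmm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\HR}{H_{\mathrm{RKKY}}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\begin{document}

\title{The RKKY Hamiltonian as the Weak Coupling Limit of the Kondo Lattice}
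\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quantum spins of fixed size, coupled by a local exchange $J$ to a gapless lattice Fermi gas in dimension $d\geq2$. For a non-nested Fermi surface we prove that the free energy per site is given, up to $o(J^2)$, by the quantum Heisenberg model with Ruderman--Kittel--Kasuya--Yosida (RKKY) couplings. This holds in the thermodynamic limit, down to zero temperature, and uniformly in the positions of the spins. If every site carries a spin, the equilibrium states converge to products of the Fermi sea with an equilibrium state of that model. For the half-filled hypercubic lattice, where the RKKY energy diverges, we find the correct energy scale and show that the spins converge to a mixture of classical N\'eel states. In the ground state these are saturated, even for spin $\frac12$.
\end{abstract}

\maketitle
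\tableofcontents

\section{Introduction and Main Results}

Much of the theory of magnetism is written in terms of spin Hamiltonians, which are meant to summarize the low energy behavior of a system of electrons. In an insulator the passage from electrons to spins is protected by a spectral gap, and there are well developed methods to control it. In a metal there is no gap. Here we justify this passage in the best known metallic case, the indirect exchange between localized moments.

The system lives on the torus $\Lambda=(\Z/L\Z)^d$, $d\geq2$. It consists of conduction electrons, with one-particle space $\ell^2(\Lambda)\otimes\mathbb C^2$, and of a quantum spin $\bS_x$ of fixed size $S\in\{\frac12,1,\dots\}$ at each site of a set $X\subset\Lambda$. On the tensor product of the fermionic Fock space and $\bigotimes_{x\in X}\mathbb C^{2S+1}$, the Hamiltonian is
\begin{equation}\label{eq:H}
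H=\dG(\xi)+JV,\qquad V=\sum_{x\in X}\bS_x\cdot\dG(\mathbf w_x),\qquad \mathbf w_x=\tfrac12|x\rangle\langle x|\otimes\boldsymbol\sigma .
\end{equation}
Here $\boldsymbol\sigma$ is the vector of Pauli matrices, and $J\neq0$ may have either sign. The band $\xi$, which includes the chemical potential, is a real function on $\T^d=(\mathbb R/2\pi\Z)^d$, acting as a Fourier multiplier with momenta in $\Lambda^*=(2\pi/L)\Lambda$. The case $X=\Lambda$ is the \emph{Kondo lattice}, and a random $X$ describes a magnetic alloy.

Ruderman and Kittel \cite{RK}, Kasuya \cite{Ka} and Yosida \cite{Yo} found that, to second order in $J$, the electrons induce an oscillating long range Heisenberg interaction between the spins. Doniach \cite{Do} argued that this interaction decides the state of the Kondo lattice at small $J$, since $J^2$ is much larger than the exponentially small energy of Kondo screening. The expected picture has a ferromagnet at low density and an antiferromagnet at half filling \cite{LC,As,CA}. The perturbative argument, however, is only justified when $|J|$ is small depending on $L$. If $L\to\infty$ first, one meets three obstacles:
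\begin{itemize}
\item the unperturbed ground state is exponentially degenerate, and there is no gap above it;
\item the spins act on the electrons as a field of size $|J|$ filling the whole volume. This field can completely change the electron states within $|J|$ of the Fermi level, and these states carry an energy of order $J^2$ per site, the very order to be computed;
\item the spins do not commute, and the induced couplings are in general not absolutely summable.
\end{itemize}
The problem is thus to decide whether the RKKY Hamiltonian describes \eqref{eq:H} in the thermodynamic limit. We obtain the following answers.
\begin{enumerate}[i)]
\item \textbf{Convergence of the free energy.} If the Fermi surface is not nested, the ground state energy and the low temperature free energy are those of the quantum RKKY Hamiltonian, up to $o(J^2)$ per site and for every $X$.
\item \textbf{Convergence of equilibrium states.} For the Kondo lattice, every limit state as $J\to0$ is the product of the Fermi sea and an RKKY equilibrium state. As the density tends to zero, these states become ferromagnetic.
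\item \textbf{The nested case.} At half filling on $\Z^d$ the RKKY description has to be replaced by a classical one. The energy scale is $J^2\log^2|J|$ for $d=2$ and $J^2\log(1/|J|)$ for $d\geq3$, and the limit state is an average of N\'eel product states.
\end{enumerate}

The rigorous results on \eqref{eq:H} that we know are of a different kind. The ground state with one conduction electron is ferromagnetic \cite{STU}. At half filling on a bipartite lattice, spin reflection positivity gives the total spin and the signs of the correlations, but not their size \cite{YS,Ts,MT}. For classical moments at half filling, the staggered configuration is optimal by the method of \cite{KL,BLS}. Effective spin Hamiltonians have been derived uniformly in the volume in the presence of a gap \cite{DFFR,BDL}, and N\'eel order in the strongly coupled Hubbard model has recently been announced in \cite{MS}. The closest work on a gapless Fermi sea is that of Frank, Lewin, Lieb and Seiringer \cite{FLLS}. They bound the energy shift caused by an arbitrary classical potential, with a non-sharp constant, and compute the second order term for a fixed integrable potential. We need the sharp constant, uniformly over fields which fill the volume and are operator valued. We are not aware of an earlier derivation of the RKKY Hamiltonian in the thermodynamic limit.

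The proof divides the coupling according to the energy transferred to the electrons. Large transfers are removed by a Schrieffer--Wolff rotation, cut off in the manner of \cite{GW}. In the remaining part, Lieb's coherent state representation \cite{Li} turns the spins into a classical field, while the electrons stay quantum. The response to this field is not perturbative, and we control it by a trace identity which shows that no gap opens at the Fermi level. The identity is a non-perturbative form of the cancellation of fermion loops at small momentum transfer \cite{NM}. In iii) we show that the limit state is an average over classical minimizers, by the convexity argument used for mean field spin systems in \cite{FSV} and for particles coupled to a semiclassical Bose field in \cite{CFO}.

We introduce the effective problems in \S\ref{sec:var} and state the results in \S\ref{sec:res}. The effective problems are studied in \S\ref{sec:eff}, the limit $J\to0$ in \S\ref{sec:limit}, and the nearest neighbor band in \S\ref{sec:nn}.

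\subsection{RKKY variational problems}\label{sec:var}

We write $dk$ and $|\cdot|$ for the normalized Haar measure on $\T^d$, and $|q|$ for the distance of $q\in\T^d$ from $0$. In i) and ii) we assume the following about the Fermi surface $\Sigma=\{\xi=0\}$:
\begin{itemize}
\item[(A)] $\xi$ is real analytic, $\nabla\xi\neq0$ on $\Sigma$, and no translation by $q\neq0$ maps a connected component of $\Sigma$ into $\Sigma$.
\end{itemize}
The \emph{Lindhard function} is
\[
\chi(q)=\int D(\xi_k,\xi_{k+q})\,dk\quad(q\neq0),\qquad D(a,b)=\frac{\mathbf 1(ab<0)}{|a|+|b|},\qquad \chi(0)=\int\delta(\xi_k)\,dk .
\]
Let $\hat\bS_q=|\Lambda|^{-1/2}\sum_{x\in X}e^{-iq\cdot x}\bS_x$ and $|\hat\bS_q|^2=\hat\bS_q^*\cdot\hat\bS_q=|\hat\bS_{-q}|^2$. For a real even function $g$ on $\T^d$ we set
\begin{equation}\label{eq:h}
h[g]=-\frac14\sum_{q\in\Lambda^*}g(q)\,|\hat\bS_q|^2,\qquad \HR=h[\chi].
\end{equation}
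Thus $\HR$ is the Heisenberg Hamiltonian whose couplings are proportional to the Fourier coefficients of $\chi$. Since $\sum_q|\hat\bS_q|^2=S(S+1)|X|$,
\begin{equation}\label{eq:hnorm}
\|h[g]\|\leq\tfrac14S(S+1)\|g\|_\infty|\Lambda| .
\end{equation}
The free energy per site of an operator $B$ is $f_T(B)=-T|\Lambda|^{-1}\log\Tr e^{-B/T}$, with $f_0(B)=|\Lambda|^{-1}\inf\operatorname{spec}B$. The Gibbs state at $T=0$ is the normalized ground state projection.

For a translation invariant state $\nu$ of the spins on $\Z^d$, let $\ent(\nu)$ be its mean entropy. Let $\mathcal S_\nu$ be the positive measure on $\T^d$ with Fourier coefficients $\nu(\bS_0\cdot\bS_x)$. For $\theta\geq0$ define
\[
\EE_{g,\theta}(\nu)=-\frac14\int g\,d\mathcal S_\nu-\theta\ent(\nu).
\]
The minimizers of $\EE_{\chi,\theta}$ are the \emph{RKKY equilibrium states}.

\begin{proposition}[The RKKY problem]\label{prop:var}
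Under \emph{(A)}, $\chi$ is continuous. If $X=\Lambda$ and $g$ is continuous and even, then $\EE_{g,\theta}$ is lower semicontinuous and $\lim_{L\to\infty}f_\theta(h[g])=\min\EE_{g,\theta}$.
\end{proposition}

A classical problem appears when $g$ is concentrated at one point $Q\in\{0,\boldsymbol\pi\}$, where $\boldsymbol\pi=(\pi,\dots,\pi)$. Let $\mathfrak s(m)$ be the largest entropy of a single spin with $|\langle\bS\rangle|=m$, and set
\begin{equation}\label{eq:MF}
e^{\rm MF}_\theta=\min_{0\leq m\leq S}\Big(-\frac{m^2}4-\theta\,\mathfrak s(m)\Big).
\end{equation}
This is the Curie--Weiss problem. By strict concavity of the Brillouin function it has a unique minimizer $m_\theta$. One has $m_0=S$, and $m_\theta>0$ exactly when $\theta<S(S+1)/6$. Let $\nu^Q_{\bmm}$ be the product state of maximal entropy with $\langle\bS_x\rangle=e^{iQ\cdot x}\bmm$. Its average over directions, with normalized measure $d\bn$, is
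\[
\bar\nu^Q_\theta=\int_{\mathbb S^2}\nu^Q_{m_\theta\bn}\,d\bn,\qquad\text{so that}\qquad \bar\nu^Q_\theta(\bS_x\cdot\bS_y)=e^{iQ\cdot(x-y)}m_\theta^2\quad(x\neq y).
\]

\subsection{Equilibrium in the weak coupling regime}\label{sec:res}

Let $E_0$ be the ground state energy of $\dG(\xi)$, and let $\omega_\Sigma$ be the Fermi sea in infinite volume.

\begin{thm}[Free energy]\label{thm:energy}
Assume \emph{(A)}. Then
\[
\lim_{J\to0}\ \limsup_{L\to\infty}\ \sup_{X\subset\Lambda}\ \sup_{0\leq T\leq|J|^{3/2}}\ \frac1{J^2}\Big|f_T(H)-\frac{E_0}{|\Lambda|}-f_T(J^2\HR)\Big|=0 .
\]
\end{thm}

\begin{remark}[Order of the limits]
At fixed $L$, with no zero of $\xi$ in $\Lambda^*$, second order perturbation theory gives a coupling which vanishes at $q=0$. It therefore misses the energy $-\frac14J^2S^2\chi(0)$ per site of the ferromagnet. The two limits in the theorem cannot be exchanged.
\end{remark}

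\begin{definition}[Limit states]
Let $X=\Lambda$ and let $T=T(J)$ be given. A \emph{limit state} is a limit of states $\omega_n$, where $J_n\to0$ and $\omega_n$ is a limit point, as $L\to\infty$, of the Gibbs states of $H$ with coupling $J_n$ and temperature $T(J_n)$. All limits are taken on local observables.
\end{definition}

Limit states exist by compactness, and they are invariant under translations and spin rotations.

\begin{thm}[Convergence of equilibrium states (I)]\label{thm:states}
Assume \emph{(A)} and let $T=\theta J^2$, $\theta\geq0$. Every limit state has the form $\omega_\Sigma\otimes\nu$, where $\nu$ minimizes $\EE_{\chi,\theta}$.
\end{thm}

The main example is the nearest neighbor band
\begin{equation}\label{eq:nn}
\xi_k=-2\sum_{j=1}^d\cos k_j-\mu,\qquad|\mu|<2d .
\end{equation}
We show in \S\ref{sec:away} that it satisfies (A) whenever $\mu\neq0$ and $\mu\notin2d+4\Z$.

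\begin{corollary}[Ferromagnetism at low density]\label{cor:ferro}
For the band \eqref{eq:nn}, let $\omega_\Sigma\otimes\nu_\mu$ be any limit state at $T=\theta\chi(0)J^2$. Then $\nu_\mu\to\bar\nu^0_\theta$ as $\mu\downarrow-2d$. In particular, for ground states, $\nu_\mu(\bS_x\cdot\bS_y)\to S^2$ for all $x\neq y$.
\end{corollary}

At half filling, $\mu=0$, one has $\xi_{k+\boldsymbol\pi}=-\xi_k$ and $\chi(\boldsymbol\pi)=\infty$. Let $n(e)$ be the density of the distribution of $\xi_k$. It is continuous and positive at $0$ for $d\geq3$, while $n(e)=(2\pi^2)^{-1}\log(1/|e|)+O(1)$ for $d=2$. Hence, as $J\to0$,
\begin{equation}\label{eq:LJ}
\LL_J:=\int\frac{dk}{2|\xi_k|+|J|}\sim
\begin{cases}(4\pi^2)^{-1}\log^2(1/|J|),&d=2,\\ n(0)\log(1/|J|),&d\geq3.\end{cases}
\end{equation}

\begin{thm}[Convergence of equilibrium states (II)]\label{thm:neel}
Consider \eqref{eq:nn} with $\mu=0$, $X=\Lambda$ and even $L$. Let $T=\theta J^2\LL_J$, $\theta\geq0$. Then
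\[
\lim_{J\to0}\ \limsup_{L\to\infty}\Big|\frac{f_T(H)-E_0/|\Lambda|}{J^2\LL_J}-e^{\rm MF}_\theta\Big|=0,
\]
and the only limit state is $\omega_\Sigma\otimes\bar\nu^{\boldsymbol\pi}_\theta$.
\end{thm}

\begin{remark}[Classical N\'eel correlations]
At $T=0$ the coupling lowers the energy per site by $\frac14S^2J^2\LL_J(1+o(1))$, and $\langle\bS_x\cdot\bS_y\rangle\to(-1)^{|x-y|_1}S^2$ for $x\neq y$. There is no quantum reduction of the moment in the limit, even for $S=\frac12$. The correlations between different spins survive exactly for $\theta<S(S+1)/6$.
\end{remark}

\begin{remark}[What is not proved]
Order in a limit state means order of the microscopic system over distances which diverge as $J\to0$. We do not prove long range order at fixed $J$, and for $d=2$, $T>0$ it is not expected. The error in Theorem \ref{thm:energy} is measured per lattice site, so for alloys the theorem is informative at fixed concentration.
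\end{remark}

\subsection*{Conventions}
A quantity is $o(1)$ if its absolute value tends to zero when we take the supremum over $X$, $T$ and classical fields, then $\limsup_{L\to\infty}$, and then $J\to0$. The auxiliary parameters $\kappa,\eps,\ell$ are kept fixed in these limits. All estimates are meant for small $|J|$ and for $L$ large depending on $J$. Constants $C$ depend on $\xi$ and $S$, and other dependences are shown by subscripts. The von Neumann entropy is denoted by $\Ent$.

\section{Effective Minimization Problems}\label{sec:eff}

This section deals with the two effective systems: the electrons in a classical field, and the spins alone. In \S\ref{sec:lind} and \S\ref{sec:class} we assume (A).

\subsection{The Lindhard function}\label{sec:lind}

We need two volume estimates, which are proved in the Appendix.

\begin{lemma}\label{lem:vol}
For all $s>0$,
\begin{equation}\label{eq:vol1}
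|\{|\xi_k|\leq s\}|\leq Cs,\qquad \#\{k\in\Lambda^*:|\xi_k|\leq s\}\leq C(s+1/L)|\Lambda| .
\end{equation}
For every $\lambda>0$ there is $\alpha>0$ such that, for $|q|\geq\lambda$ and $s>0$,
\begin{equation}\label{eq:vol2}
|\{k:|\xi_k|\leq s,\ |\xi_{k+q}|\leq s\}|\leq C_\lambda s^{1+\alpha}.
\end{equation}
\end{lemma}

Fix an even $\varphi\in C_c^\infty((-1,1))$ with $0\leq\varphi\leq1$ and $\varphi=1$ near $0$, and let $\varphi_\kappa=\varphi(\cdot/\kappa)$. The part of $\chi$ due to energy transfers below $\kappa$ is
\[
\chi^<(q)=\int D(\xi_k,\xi_{k+q})\,\varphi_\kappa(\xi_k-\xi_{k+q})^2\,dk\quad(q\neq0),\qquad\chi^<(0)=\chi(0).
\]
We set $\chi^>=\chi-\chi^<$, and note that $\chi^<=\chi$ for large $\kappa$. For $r\in[0,1]$ let $\xi_{r,q}(k)=(1-r)\xi_k+r\xi_{k+q}$.

\begin{lemma}\label{lem:chi}
Let $p$ be continuous, with $\int p=1$ and $|p(e)|\leq C(1+|e|)^{-4}$, and put $p_t=t^{-1}p(\cdot/t)$. Then, uniformly in $q$,
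\begin{equation}\label{eq:chit}
\int_0^1dr\int dk\ p_t(\xi_{r,q}(k))\,\varphi_\kappa(\xi_k-\xi_{k+q})^2\xrightarrow[t\to0]{}\chi^<(q).
\end{equation}
In particular $\chi^<$ and $\chi$ are continuous. Moreover $\int\chi^<dq\leq C\kappa$.
\end{lemma}

\begin{proof}
Take $\lambda$ small. For $|q|\leq\lambda$ the cutoff equals $1$ and $\xi_{r,q}$ is $C^1$-close to $\xi$. Its distribution therefore has a density near $0$ which is jointly continuous in $r$, $q$ and the energy. So the left side of \eqref{eq:chit} converges uniformly for $|q|\leq\lambda$, and its limit at $q=0$ is $\chi(0)$. It remains to prove uniform convergence to $\chi^<$ on $|q|\geq\lambda$, for every $\lambda>0$.

Let $D_t(a,b)=\int_0^1p_t((1-r)a+rb)\,dr$. We claim that $|D_t(a,b)|\leq C/(|a|+|b|)$. If $|a-b|\geq\frac12\max(|a|,|b|)$, this follows from $|D_t|\leq\|p\|_1/|a-b|$. Otherwise it follows from $|p_t(e)|\leq C/|e|$.

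Now put $a=\xi_k$ and $b=\xi_{k+q}$. By \eqref{eq:vol2} and a dyadic decomposition, the region $|a|+|b|\leq s$ contributes at most $C_\lambda s^\alpha$ to either side of \eqref{eq:chit}. On its complement both kernels are bounded by $C/s$, and the set where $\min(|a|,|b|)\leq\sqrt t$ has measure at most $C\sqrt t$. Off this set, the decay of $p$ gives $|D_t-D|\leq Ct$. We let $t\to0$ and then $s\to0$.

Finally, $|a-b|=|a|+|b|$ when $ab<0$. Thus $\int\chi^<dq$ is at most the integral of $(|\xi_k|+|\xi_{k'}|)^{-1}$ over $|\xi_k|+|\xi_{k'}|\leq\kappa$, which is $O(\kappa)$ by \eqref{eq:vol1}.
\end{proof}

\subsection{The Fermi sea in a classical exchange field}\label{sec:class}

For a one-particle operator $w$ and a function $g$, let $g(\ad\xi)w$ be the operator with matrix elements $g(\xi_k-\xi_{k'})w_{kk'}$ in momentum space. Given $\bmm:\Lambda\to\mathbb R^3$ with $|\bmm|\leq S+1$, we consider
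\begin{equation}\label{eq:W}
W=\frac J2\,\varphi_\kappa(\ad\xi)(\bmm\cdot\boldsymbol\sigma),\qquad
W_{kk'}=\frac{J}{2|\Lambda|^{1/2}}\,\varphi_\kappa(\xi_k-\xi_{k'})\,\hat\bmm_{k-k'}\cdot\boldsymbol\sigma ,
\end{equation}
with $\hat\bmm_q$ normalized like $\hat\bS_q$. If $\varphi_\kappa(e)=\int\check\varphi_\kappa(t)e^{ite}dt$, then
\begin{equation}\label{eq:Wint}
W=\frac J2\int\check\varphi_\kappa(t)\,e^{it\xi}(\bmm\cdot\boldsymbol\sigma)e^{-it\xi}\,dt,\qquad\text{so that}\qquad\|W\|\leq C|J| .
\end{equation}
Let $E(w)=\frac12\tr(w-|w|)$ be the ground state energy of $\dG(w)$.

\begin{proposition}[Uniform second order formula]\label{prop:class}
For fixed $\kappa$, uniformly in $\bmm$,
\[
E(\xi+W)-E(\xi)=-\frac{J^2}4\sum_{q\in\Lambda^*}\chi^<(q)\,|\hat\bmm_q|^2+o(1)J^2|\Lambda| .
\]
\end{proposition}

The proof rests on a lemma about the energy scale $|J|$, where $W$ is not a small perturbation. We write $\tau=|\Lambda|^{-1}\tr$, $\|B\|_2^2=\tau(B^*B)$, and $R=(\xi+W-i\zeta)^{-1}$ for $\zeta>0$. The lemma says that the density of states is flat on that scale.

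\begin{lemma}\label{lem:flat}
Fix $\eps\in(0,1]$. For $\eps|J|\leq\zeta\leq|J|/\eps$ we have $\|R\|_2^2\leq C_\eps/|J|$ and, uniformly in $\zeta$ and $\bmm$,
\[
|J|\,\tau(R^2)=o(1).
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\eps$ and $\kappa$. Let $G=(|\xi|+|J|)^{-1}$. From $\xi R=1+(i\zeta-W)R$ we get $\|G^{-1}R\|\leq C$, and in the same way $\|RG^{-1}\|\leq C$. By \eqref{eq:vol1}, $\|R\|_2^2\leq C\tau(G^2)\leq C/|J|$.

Let $v=\nabla\xi$, and choose a smooth vector field $u$ on $\T^d$ with $u\cdot v=1$ near $\Sigma$. Let $U_j$ be multiplication by $e^{2\pi ix_j/L}$, and set
\[
\partial_jB=\frac L{2\pi}(U_j^*BU_j-B).
\]
Then $\tau(\partial_jB)=0$ for every $B$. On a smooth Fourier multiplier, $\partial_j$ is the derivative in $k_j$ up to $O(1/L)$. Since $U_j$ commutes with $\bmm\cdot\boldsymbol\sigma$, \eqref{eq:Wint} gives $\|\partial_jW\|\leq C|J|$. We apply the resolvent identity in $\sum_j\tau(\partial_j(u_jR))=0$ and obtain
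\[
\sum_j\tau\big(u_jR(v_j+\partial_jW)R\big)=\tau\big((\operatorname{div}u)R\big)+O_J(1/L).
\]
The trace on the right is $O(\|R\|_2)=O(|J|^{-1/2})$. The terms containing $\partial_jW$ are $O(|J|\|R\|_2^2)=O(1)$. Next we use $u_jR=Ru_j-R[u_j,W]R$. As $1-u\cdot v$ vanishes near $\Sigma$, we have $\|(1-u\cdot v)R\|\leq C$, and so
\begin{equation}\label{eq:virial}
\tau(R^2)=\sum_j\tau\big([u_j,W]\,Rv_jR^2\big)+O(|J|^{-1/2}).
\end{equation}
Writing $Rv_jR^2=G\,(G^{-1}R)\,v_jR\,(RG^{-1})\,G$, we bound the $j$th trace by $C\|G[u_j,W]G\|_2\|R\|_2$. The commutator has matrix elements $(u_j(k)-u_j(k'))W_{kk'}$, and $\sum_q|\hat\bmm_q|^2\leq C|\Lambda|$. Hence
\[
\|G[u_j,W]G\|_2^2\leq CJ^2\max_{q\in\Lambda^*}\frac{|q|^2}{|\Lambda|}\sum_{k\in\Lambda^*}G_k^2G_{k+q}^2 .
\]
At fixed $J$ the Riemann sums converge uniformly in $q$. It is therefore enough to show that
\[
\sup_q\ |q|^2\,|J|^3\int G_k^2G_{k+q}^2\,dk\xrightarrow[J\to0]{}0 .
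\]
For $|q|\leq\lambda$ this expression is at most $\lambda^2|J|^3\int G_k^4\,dk\leq C\lambda^2$. For $|q|\geq\lambda$ we separate the set in \eqref{eq:vol2} from its complement, and get the bound $C_\lambda s^{1+\alpha}/|J|+CJ^2/s^2$. This tends to zero for $s=|J|^\beta$ with $(1+\alpha)^{-1}<\beta<1$. Since $\lambda$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:class}]
Let $R_0=(\xi-i\zeta)^{-1}$. For real $e$ one has $\int_0^\infty(\zeta^2\operatorname{Re}(e-i\zeta)^{-2}+1)\,d\zeta=\pi|e|$. Since $\tr W=0$, this gives
\begin{equation}\label{eq:rep}
\frac{E(\xi+W)-E(\xi)}{|\Lambda|}=-\frac1{2\pi}\int_0^\infty\zeta^2\operatorname{Re}\tau(R^2-R_0^2)\,d\zeta .
\end{equation}
We fix a small $\eps$ and split the integral at $\eps|J|$ and at $t=|J|/\eps$.

For $\zeta\leq|J|$ we have $\zeta^2R^*R\leq J^2((\xi+W)^2+J^2)^{-1}$. By the first bound of Lemma \ref{lem:flat}, used at $\zeta=|J|$, the range $\zeta\leq\eps|J|$ contributes at most $C\eps J^2$. By the second bound, the range $\eps|J|\leq\zeta\leq t$ contributes $o(1)J^2$. Both statements also hold for $R_0$, which is the case $\bmm=0$.

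For $\zeta\geq t$ we expand $R$ in powers of $W$. The first order term of $\tau(R^2)$ vanishes, because the Pauli matrices are traceless. The term of order $n$ is bounded by $(n+1)(\|W\|/\zeta)^n\|R_0\|_2^2$, and $\|R_0\|_2^2\leq C/\zeta$ by \eqref{eq:vol1}. So the orders $n\geq3$ contribute at most $C|J|^3/t=C\eps J^2$.

The second order term is $\frac12\partial_z^2\,\tau(R_0WR_0W)$, with $z=i\zeta$. By the formula $(a-z)^{-1}(b-z)^{-1}=\int_0^1((1-r)a+rb-z)^{-2}dr$, it equals
\[
\frac{J^2}{2|\Lambda|^2}\sum_{q,k}|\hat\bmm_q|^2\,\varphi_\kappa(\xi_k-\xi_{k+q})^2\int_0^1\frac{3\,dr}{(\xi_{r,q}(k)-i\zeta)^4}.
\]
An elementary integration gives
\[
\frac3\pi\int_t^\infty\zeta^2\operatorname{Re}(e-i\zeta)^{-4}d\zeta=p_t(e),\qquad p(e)=\frac{3-e^2}{\pi(1+e^2)^3},\qquad\int p=1 .
\]
The contribution to \eqref{eq:rep} is thus $-\frac{J^2}{4|\Lambda|}\sum_q|\hat\bmm_q|^2$ times a Riemann sum for the left side of \eqref{eq:chit}. By Lemma \ref{lem:chi} this sum is $\chi^<(q)+o(1)$, uniformly in $q$. The total error is at most $(C\eps+o(1))J^2$, and $\eps$ is arbitrary.
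\end{proof}

\subsection{Spin functionals and their classical limit}

We use the following standard facts on quantum spin systems \cite[\S4.3, \S6.2.4]{BR}. The mean entropy is upper semicontinuous, and it is the infimum of the entropies per site of finite cubes. A periodic state is an average of ergodic states, and its mean entropy is the average of theirs. For a finite range interaction, the limiting free energy is the minimum of mean energy minus $\theta$ times mean entropy.

\begin{proof}[Proof of Proposition \ref{prop:var}]
The continuity of $\chi$ is part of Lemma \ref{lem:chi}. If $g$ is a trigonometric polynomial, $h[g]$ has finite range and the other statements are the facts just quoted. By \eqref{eq:hnorm} and $\mathcal S_\nu(\T^d)=S(S+1)$, they extend to continuous $g$ by uniform approximation.
\end{proof}

The same approximation, together with subadditivity of the entropy, shows that
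\begin{equation}\label{eq:lsc}
\liminf_{L\to\infty}\frac{\Tr\rho_Lh[g]-\theta\Ent\rho_L}{|\Lambda|}\geq\EE_{g,\theta}(\nu)
\end{equation}
whenever translation invariant spin states $\rho_L$ on tori converge locally to $\nu$.

We say that continuous even functions $g_n\geq0$ \emph{concentrate at} $Q$ if $\limsup_n\max g_n\leq1$ and $g_n\to0$ uniformly outside every neighborhood of $Q$.

\begin{lemma}\label{lem:MF}
Let $g_n$ concentrate at $Q\in\{0,\boldsymbol\pi\}$, and let $\nu_n$ be translation invariant states. Then $\liminf_n\EE_{g_n,\theta}(\nu_n)\geq e^{\rm MF}_\theta$. If the $\nu_n$ are rotation invariant and $\EE_{g_n,\theta}(\nu_n)\to e^{\rm MF}_\theta$, then $\nu_n\to\bar\nu^Q_\theta$.
\end{lemma}

\begin{proof}
Passing to subsequences, we may assume $\nu_n\to\nu$. For a cube $B$ of even side, let
\[
F_B(q)=\Big|\frac1{|B|}\sum_{x\in B}e^{i(q-Q)\cdot x}\Big|^2,\qquad\mathbf M_B=\frac1{|B|}\sum_{x\in B}e^{iQ\cdot x}\bS_x .
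\]
Since $F_B\geq0$ is continuous and $F_B(Q)=1$, we have $g_n\leq F_B+\eps$ for any $\eps>0$ and large $n$. By lower semicontinuity,
\[
\liminf_n\EE_{g_n,\theta}(\nu_n)\geq\EE_{F_B,\theta}(\nu)=-\tfrac14\nu(\mathbf M_B^2)-\theta\ent(\nu).
\]
Decompose $\nu=\int\nu_a\,dP(a)$ into states which are ergodic under $(2\Z)^d$. The vector $\bmm_a=\nu_a(\mathbf M_B)$ does not depend on $B$, and ergodicity gives $\nu_a(\mathbf M_B^2)\to|\bmm_a|^2$ as $B$ grows. Subadditivity and concavity of the entropy give $\ent(\nu_a)\leq\mathfrak s(|\bmm_a|)$. Therefore
\[
\liminf_n\EE_{g_n,\theta}(\nu_n)\geq\int\Big(-\frac{|\bmm_a|^2}4-\theta\ent(\nu_a)\Big)dP(a)\geq e^{\rm MF}_\theta .
\]
Suppose that equality holds. Then $|\bmm_a|=m_\theta$ for almost every $a$. If $\theta=0$, this means $|\bmm_a|=S$, which forces $\nu_a=\nu^Q_{\bmm_a}$. If $\theta>0$, we also have $\ent(\nu_a)=\mathfrak s(|\bmm_a|)$. Equality in subadditivity on every cube makes $\nu_a$ a product state, and strict concavity identifies its factors, so again $\nu_a=\nu^Q_{\bmm_a}$. Averaging over rotations gives $\nu=\bar\nu^Q_\theta$.
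\end{proof}

\section{Free Energies and Equilibrium States in the Weak Coupling Regime}\label{sec:limit}

We now return to the Hamiltonian \eqref{eq:H}, and first collect some facts which do not require (A). Let $\Pi=\mathbf 1(\xi<0)$, let $\Omega$ be the corresponding Slater determinant, and put $K=\dG(\xi)-E_0\geq0$. We call a momentum \emph{occupied} if $\xi_k<0$ and \emph{empty} otherwise.

Write each annihilation operator at the site $y$ as $c_{y\sigma}=a_{y\sigma}+b_{y\sigma}^*$, where $a_{y\sigma}$ annihilates a particle and $b_{y\sigma}$ annihilates a hole in $\Omega$. Set $N_y=\sum_\sigma(a^*_{y\sigma}a_{y\sigma}+b^*_{y\sigma}b_{y\sigma})$. The number of excitations satisfies, for every $s>0$,
\begin{equation}\label{eq:N}
N:=\sum_yN_y\leq K/s+2\,\#\{k\in\Lambda^*:|\xi_k|<s\}.
\end{equation}
A \emph{monomial} is a product of spin components and of an even number of operators $c_{y\sigma},c^*_{y\sigma}$. For an operator $O$, let $\bar O=\langle\Omega|O|\Omega\rangle$, which acts on the spins. If $O$ is a monomial, Wick ordering writes $O-\bar O$ as a sum of bounded terms, each of which ends with an $a$ or $b$, or begins with an $a^*$ or $b^*$. Hence, for every state $\Gamma$,
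\begin{equation}\label{eq:wick}
|\Tr\Gamma(O-\bar O)|\leq C\sum_{y\in\operatorname{supp}O}(\Tr\Gamma N_y)^{1/2},
\end{equation}
where $C$ depends on the degree of $O$.

Finally, let $|\bn\rangle$ be the product of the spin coherent states with directions $(\bn_x)_{x\in X}$. Let $dP_\bn=|\bn\rangle\langle\bn|\prod_x(2S+1)\,d\bn_x$, and put $\bmm_x=(S+1)\bn_x$ for $x\in X$ and $\bmm_x=0$ otherwise. By \cite{Li}, $\int dP_\bn=1$ and $\int\bmm_x\,dP_\bn=\bS_x$. Products over distinct sites are therefore reproduced exactly, and on the diagonal $S(S+1)$ is replaced by $(S+1)^2$:
\begin{equation}\label{eq:coh}
\int|\hat\bmm_q|^2\,dP_\bn=|\hat\bS_q|^2+(S+1)\frac{|X|}{|\Lambda|}.
\end{equation}
The last term would change the energy at order $J^2$ if it were applied to the whole coupling. For this reason we first remove the large energy transfers. In the rest of this section we assume (A).

\subsection{Removal of large energy transfers}

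For a smooth function $g$ define
\[
V[g]=\sum_{x\in X}\bS_x\cdot\dG\big(g(\ad\xi)\mathbf w_x\big),\qquad V^<=V[\varphi_\kappa],\qquad A=V[\psi],\quad\psi(e)=\frac{1-\varphi_\kappa(e)}e .
\]
Then $A^*=-A$ and $[A,\dG(\xi)]=V^<-V$.

\begin{lemma}\label{lem:SW}
For fixed $\kappa$,
\begin{equation}\label{eq:SW}
e^{JA}He^{-JA}=E_0+K+JV^<+J^2B+o(1)J^2|\Lambda|
\end{equation}
in operator norm, where $B=\frac12[A,V+V^<]$ satisfies
\begin{equation}\label{eq:B}
\|\bar B-h[\chi^>]\|=o(1)|\Lambda|,\qquad\pm(B-\bar B)\leq C_\kappa\big(|J|^{1/4}|\Lambda|+|J|^{-3/4}K\big).
\end{equation}
Moreover $\|e^{JA}Oe^{-JA}-O\|\leq C_{\kappa,O}|J|$ for every fixed monomial $O$.
\end{lemma}

\begin{proof}
Call an operator \emph{quasi-local} if it is a combination of monomials of bounded degree, and the absolute sum of the coefficients of the monomials touching any given site is bounded, uniformly in $L$ and $X$. Such an operator has norm $O(|\Lambda|)$. Monomials with disjoint supports commute. So the commutator of two quasi-local operators is quasi-local, and the commutator of a quasi-local operator with a fixed monomial is bounded.

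The smooth function $g(\xi_k-\xi_{k'})$ on $\T^{2d}$ has summable Fourier coefficients. Hence $V[g]$ is quasi-local, and so is $\dG(\xi)$. Taylor's formula in $J$ now gives \eqref{eq:SW}, with a remainder bounded by $C_\kappa|J|^3|\Lambda|$. It also gives the last statement.

Taking the trace over the electron spin, we find $\overline{V[g]}=0$ and
\[
\overline{V[g]V[g']}=\frac1{2|\Lambda|}\sum_{k\text{ occupied}}\ \sum_{k'\text{ empty}}g(\xi_k-\xi_{k'})\,g'(\xi_{k'}-\xi_k)\,|\hat\bS_{k'-k}|^2 .
\]
We apply this to $\psi$ and $1+\varphi_\kappa$, in both orders. The result is $\bar B=h[\chi_L^>]$, where
\[
\chi^>_L(q)=\frac1{|\Lambda|}\sum_k\frac{1-\varphi_\kappa(\xi_k-\xi_{k+q})^2}{|\xi_k|+|\xi_{k+q}|}
\]
and the sum is over those $k$ for which exactly one of $k$, $k+q$ is occupied. The summand is bounded, and it is Lipschitz on every grid cell that avoids $\Sigma\cup(\Sigma-q)$. So $\chi^>_L-\chi^>\to0$ uniformly on $\Lambda^*$, and \eqref{eq:hnorm} gives the first bound in \eqref{eq:B}.

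For the second bound we sum \eqref{eq:wick} over the monomials of $B$ and use $\sqrt a\leq\eta+a/\eta$. This gives $\pm(B-\bar B)\leq C_\kappa(\eta|\Lambda|+N/\eta)$. We take $\eta=|J|^{1/4}$, and use \eqref{eq:N} and \eqref{eq:vol1} with $s=|J|^{1/2}$.
\end{proof}

\subsection{Free energy upper bound}

\begin{proposition}[Upper bound]\label{prop:up}
Uniformly in $X$ and $T\geq0$,
\[
f_T(H)\leq E_0/|\Lambda|+f_T(J^2\HR)+o(1)J^2 .
\]
\end{proposition}

\begin{proof}
Given $\eps>0$, choose a real even trigonometric polynomial $g$ with $\|g-\chi\|_\infty\leq\eps$. Divide $\Lambda$ into boxes with sides between $\ell$ and $2\ell$, and obtain $h'$ from $h[g]$ by deleting the couplings between different boxes. For $\ell$ large depending on $\eps$, we have $\|h'-\HR\|\leq C\eps|\Lambda|$.

Let $\rho$ be the Gibbs state of $J^2h'$ at temperature $T$. It is a product of rotation invariant states of the boxes, so spins in different boxes are uncorrelated and have mean zero. Thus $\Tr\rho|\hat\bS_q|^2\leq C\ell^d$ for every $q$, and Lemma \ref{lem:chi} gives
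\[
|\Tr\rho\,h[\chi^<]|\leq(C\ell^d\kappa+o(1))|\Lambda| .
\]
We use the trial state $e^{-JA}(|\Omega\rangle\langle\Omega|\otimes\rho)e^{JA}$, whose entropy is $\Ent\rho$. By Lemma \ref{lem:SW} and $\overline{V^<}=0$, its energy is $E_0+J^2\Tr\rho\,h[\chi^>]+o(1)J^2|\Lambda|$. Since $h[\chi^>]=\HR-h[\chi^<]$, the Gibbs variational principle yields
\[
f_T(H)\leq E_0/|\Lambda|+f_T(J^2\HR)+\big(C\eps+C\ell^d\kappa+o(1)\big)J^2 .
\]
We let $\kappa\to0$ and then $\eps\to0$.
\end{proof}

\subsection{Free energy lower bound}

The lower bound is an operator inequality.

\begin{proposition}[Lower bound]\label{prop:low}
For fixed $\kappa$, with $C$ independent of $\kappa$,
\begin{equation}\label{eq:low}
e^{JA}He^{-JA}\geq E_0+|J|^{1/2}K+J^2\HR-\big(C\kappa+o(1)\big)J^2|\Lambda| .
\end{equation}
\end{proposition}

\begin{proof}
The operator $V^<$ is linear in the spins. With $W$ as in \eqref{eq:W}, we therefore have
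\[
K+JV^<=\int\big(\dG(\xi+W)-E_0\big)\otimes dP_\bn\geq\int\big(E(\xi+W)-E(\xi)\big)\,dP_\bn .
\]
Proposition \ref{prop:class} is uniform in $\bmm$, so it can be inserted under the integral. By \eqref{eq:coh} and $\sum_q\chi^<(q)\leq(C\kappa+o(1))|\Lambda|$,
\[
K+JV^<\geq J^2h[\chi^<]-\big(C\kappa+o(1)\big)J^2|\Lambda| .
\]
Let $\delta=|J|^{1/2}$. We use this inequality with $J/(1-2\delta)$ in place of $J$ and multiply it by $1-2\delta$. By \eqref{eq:hnorm}, the same lower bound then holds for $(1-2\delta)K+JV^<$. On the other hand, \eqref{eq:B} gives
\[
J^2B\geq J^2h[\chi^>]-C_\kappa|J|^{5/4}K-o(1)J^2|\Lambda| .
\]
We add the two bounds and use \eqref{eq:SW}. As $C_\kappa|J|^{5/4}\leq\delta$ for small $J$, we obtain \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
The operators $K$ and $\HR$ act on different factors, so their free energies add. For $T\leq|J|^{3/2}$ and $\delta=|J|^{1/2}$, \eqref{eq:vol1} gives
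\begin{equation}\label{eq:fK}
f_T(\delta K)\geq f_T(\tfrac\delta2K)=-\frac{2T}{|\Lambda|}\sum_{k\in\Lambda^*}\log\big(1+e^{-\delta|\xi_k|/2T}\big)\geq-CT\Big(\frac T\delta+\frac1L\Big)=o(1)J^2 .
\end{equation}
Hence \eqref{eq:low} implies $f_T(H)\geq E_0/|\Lambda|+f_T(J^2\HR)-(C\kappa+o(1))J^2$. We let $\kappa\to0$ and combine this with Proposition \ref{prop:up}.
\end{proof}

\subsection{Convergence of equilibrium states}

\begin{proof}[Proof of Theorem \ref{thm:states}]
Let $\omega$ be a limit state and fix $\kappa$. Let $\Gamma$ be the Gibbs state, $\tilde\Gamma=e^{JA}\Gamma e^{-JA}$, and $\rho$ the spin marginal of $\tilde\Gamma$. These states are translation invariant. By Lemma \ref{lem:SW}, $\tilde\Gamma$ also converges to $\omega$, along subsequences of the sequences that define $\omega$.

Take the expectation of \eqref{eq:low} in $\tilde\Gamma$ and subtract $T\Ent\tilde\Gamma$. By subadditivity, $\Ent\tilde\Gamma$ is at most $\Ent\rho$ plus the entropy of the electrons. The latter is controlled by one half of the term $|J|^{1/2}K$, through \eqref{eq:fK}. Comparing with Proposition \ref{prop:up}, we obtain
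\begin{equation}\label{eq:states}
\frac{\Tr\tilde\Gamma K}{2|J|^{3/2}|\Lambda|}+\frac{\Tr\rho\HR-\theta\Ent\rho}{|\Lambda|}\leq f_\theta(\HR)+C\kappa+o(1).
\end{equation}
The second term is at least $f_\theta(\HR)$, so $\Tr\tilde\Gamma K=o(1)|\Lambda|$. By \eqref{eq:N} and translation invariance, $\Tr\tilde\Gamma N_y=o(1)$ for every $y$. Then \eqref{eq:wick} shows that $\omega=\omega_\Sigma\otimes\nu$, where $\nu$ is the limit of $\rho$.

Now drop the first term in \eqref{eq:states}. We let $L\to\infty$ using \eqref{eq:lsc}, and then $J\to0$ using lower semicontinuity. By Proposition \ref{prop:var}, $\EE_{\chi,\theta}(\nu)\leq\min\EE_{\chi,\theta}+C\kappa$. Since $\nu$ does not depend on $\kappa$, it is a minimizer.
\end{proof}

\section{The Nearest Neighbor Band}\label{sec:nn}

It remains to prove the statements about the band \eqref{eq:nn}. Both parts use the fact that $\xi_{r,q}$ is again a cosine band. For suitable phases $\vartheta_j$,
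\begin{equation}\label{eq:cos}
\xi_{r,q}(k)=-2\sum_jt_j\cos(k_j+\vartheta_j)-\mu,\qquad t_j=\big(1-4r(1-r)\sin^2(q_j/2)\big)^{1/2}.
\end{equation}

\subsection{Away from half filling}\label{sec:away}

We first check (A) for $\mu\neq0$, $\mu\notin2d+4\Z$. The second condition says that $0$ is a regular value of $\xi$.

Write $\xi_k=-P(e^{ik})$, with $P(z)=\mu+\sum_j(z_j+z_j^{-1})$. This Laurent polynomial is irreducible. Indeed, $z_dP=z_d^2+cz_d+1$, so it suffices to see that $c^2-4$ is not a square. Fix $z_2,\dots,z_{d-1}$ so that $c=c_0+z_1+z_1^{-1}$ with $c_0\neq0$; for $d=2$ we have $c_0=\mu$. Then $(c-2)(c+2)$ has a simple zero in $z_1\neq0$, as required.

Suppose that $\xi_{k+q}$ vanishes on a component of $\Sigma$. By analytic continuation, $P(e^{iq_1}z_1,\dots,e^{iq_d}z_d)$ vanishes on an open subset of the complex hypersurface $\{P=0\}$. It is therefore a multiple of $P$. The two polynomials contain the same monomials, so the factor is a constant, and it equals $1$ because $\mu\neq0$. Hence $q=0$.

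\begin{proof}[Proof of Corollary \ref{cor:ferro}]
Let $\eta=\mu+2d$ be small. Constants in this proof do not depend on $\eta$. We compute $\chi$ from Lemma \ref{lem:chi}, with large $\kappa$, with $p\geq0$ supported in $[-1,1]$, and with $t\leq\eta$. By \eqref{eq:cos}, $\xi_{r,q}$ has the same distribution as
\[
\sum_j2t_j(1-\cos k_j)-\eta',\qquad\eta'=\eta-2\sum_j(1-t_j)\leq\eta .
\]
Thus $p_t(\xi_{r,q})$ vanishes identically unless $\sum_j(1-t_j)\leq\eta$. Since $1-t_j\geq2r(1-r)\sin^2(q_j/2)$, this confines $r$ to a set of measure at most $C\eta/|q|^2$.

For such $r$, the substitution $u_j=2t_j^{1/2}\sin(k_j/2)$ shows that $\sum_j2t_j(1-\cos k_j)$ has density $c_de^{d/2-1}(1+O(\eta))$ at energies $0<e\leq2\eta$, where $c_d>0$ depends only on $d$. In particular $\chi(0)=c_d\eta^{d/2-1}(1+O(\eta))$. Letting $t\to0$, we find
\[
g_\mu(q):=\chi(q)/\chi(0)\leq(1+C\eta)\min\{1,C\eta/|q|^2\}.
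\]
So $g_\mu$ concentrates at $0$ as $\eta\to0$. By Theorem \ref{thm:states}, $\nu_\mu$ minimizes $\EE_{g_\mu,\theta}$. As $g_\mu\geq0$ and $g_\mu(0)=1$,
\[
\EE_{g_\mu,\theta}(\nu_\mu)\leq\EE_{g_\mu,\theta}(\bar\nu^0_\theta)\leq e^{\rm MF}_\theta .
\]
Lemma \ref{lem:MF} now gives the claim.
\end{proof}

\subsection{Half filling}

Let $\mu=0$. Errors of order $J^2$ are now negligible, so the rotation $e^{JA}$ is not needed. The role of $\chi$ is played by the continuous function
\[
\chi_J(q)=\int\frac{\mathbf 1(\xi_k\xi_{k+q}<0)}{|\xi_k|+|\xi_{k+q}|+|J|}\,dk .
\]

\begin{lemma}\label{lem:conc}
The functions $g_J=\chi_J/\LL_J$ concentrate at $\boldsymbol\pi$ as $J\to0$, and $\int\chi_J\,dq\leq C$.
\end{lemma}

\begin{proof}
Convexity of $a\mapsto1/a$ gives $\chi_J\leq\LL_J$. Also $\int\chi_J\,dq\leq(\int|\xi_k|^{-1/2}dk)^2<\infty$.

If $ab<0$, the set of $r\in[0,1]$ with $|(1-r)a+rb|\leq|J|$ has measure at least $|J|/(|a|+|b|+|J|)$. Hence
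\[
\chi_J(q)\leq\int_0^1|J|^{-1}\big|\{|\xi_{r,q}|\leq|J|\}\big|\,dr .
\]
Esseen's inequality \cite{Es} states that a random variable with characteristic function $\phi$ lies in $[-s,s]$ with probability at most $Cs\int_0^{1/s}|\phi(y)|\,dy$. By \eqref{eq:cos}, the characteristic function of $\xi_{r,q}$ is a product of Bessel functions, and it is bounded by $C\prod_j(1+t_j|y|)^{-1/2}$.

We have $1\geq t_j\geq\max\{|1-2r|,|\cos(q_j/2)|\}$. If $|q-\boldsymbol\pi|\geq\lambda$, one of the $t_j$ is therefore at least $c\lambda$. For $d=2$ the product is then at most $C_\lambda|1-2r|^{-1/2}(1+|y|)^{-1}$. For $d\geq3$ we keep two further factors with exponent $\frac13$, and get $C_\lambda|1-2r|^{-2/3}(1+|y|)^{-7/6}$. It follows that $\chi_J(q)\leq C_\lambda\log(1/|J|)$ for $d=2$ and $\chi_J(q)\leq C_\lambda$ for $d\geq3$. Both bounds are $o(\LL_J)$ by \eqref{eq:LJ}.
\end{proof}

\begin{lemma}\label{lem:half}
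For fixed $\eps\in(0,\frac14)$,
\[
H\geq E_0+\eps K+J^2\LL_J\big(h[g_J]-(C\eps+o(1))|\Lambda|\big).
\]
\end{lemma}

\begin{proof}
Let $W=\frac J2\bmm\cdot\boldsymbol\sigma$ with $|\bmm|\leq S+1$. Let $0\leq\gamma\leq1$ be a one-particle density matrix, and put $Y=\gamma-\Pi$. As in \cite{FLLS}, we use the blocks $Y^{++}=\Pi^\perp Y\Pi^\perp\geq0$ and $Y^{--}=\Pi Y\Pi\leq0$. The operator $Z=Y^{++}-Y^{--}$ satisfies $Y^2\leq Z\leq1$ and $\tr\xi Y=\tr|\xi|Z$. Also $\tr W\Pi=0$.

The diagonal blocks obey
\[
|\tr W(Y^{++}+Y^{--})|+|J|\tr Z\leq C|J|\tr Z\leq\eps\tr|\xi|Z+2C|J|\,\#\{k\in\Lambda^*:|\xi_k|\leq C|J|/\eps\}.
\]
By the behavior of $n(e)$ near $0$ and \eqref{eq:LJ}, the last term is $o(1)J^2\LL_J|\Lambda|$. For the off-diagonal blocks we use
\[
\tr\big(|\xi|+\tfrac12|J|\big)Z\geq\sum_{k\text{ empty}}\ \sum_{k'\text{ occupied}}\big(|\xi_k|+|\xi_{k'}|+|J|\big)\tr_{\mathbb C^2}Y_{kk'}^*Y_{kk'},
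\]
and complete the square in each $Y_{kk'}$. The resulting Riemann sums converge uniformly to $\chi_J$, as in the proof of Lemma \ref{lem:SW}. This gives
\[
(1-\eps)\tr\xi Y+\tr W\gamma\geq-\frac{J^2}{4(1-2\eps)}\sum_q\chi_J(q)|\hat\bmm_q|^2-o(1)J^2\LL_J|\Lambda| .
\]
As $\gamma$ is arbitrary, the right side is a lower bound for $(1-\eps)K+\dG(W)$. We integrate it against $dP_\bn$. By Lemma \ref{lem:conc}, the last term in \eqref{eq:coh} costs only $CJ^2|\Lambda|$. By \eqref{eq:hnorm}, the factor $(1-2\eps)^{-1}$ costs $C\eps J^2\LL_J|\Lambda|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neel}]
For the upper bound, put the spins in the product state $\nu^{\boldsymbol\pi}_{\bmm}$ with $\bmm=(0,0,m_\theta)$. Put the electrons in a ground state of the operator $\xi+\frac J2m_\theta e^{i\boldsymbol\pi\cdot x}\sigma^3$. This operator is traceless, and its square is $\xi^2+J^2m_\theta^2/4$. As $L\to\infty$, the energy per site of the trial state, minus $E_0/|\Lambda|$, tends to
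\[
\int\Big(|\xi_k|-\sqrt{\xi_k^2+J^2m_\theta^2/4}\Big)dk\leq-\frac{J^2m_\theta^2}4\int\frac{dk}{2|\xi_k|+|J|S/2}=-\frac{m_\theta^2}4J^2\LL_J(1+o(1)).
\]
Its entropy per site is $\mathfrak s(m_\theta)$. Hence $f_T(H)-E_0/|\Lambda|\leq(e^{\rm MF}_\theta+o(1))J^2\LL_J$.

For the lower bound, let $\Gamma$ be the Gibbs state and $\rho$ its spin marginal. Since $\Sigma$ has measure zero and $T\to0$, dominated convergence gives $f_T(\frac\eps2K)=o(1)T$. Lemma \ref{lem:half} and subadditivity of the entropy then imply, as in \eqref{eq:states},
\[
\frac{f_T(H)-E_0/|\Lambda|}{J^2\LL_J}\geq\frac{\eps\Tr\Gamma K}{2J^2\LL_J|\Lambda|}+\frac{\Tr\rho\,h[g_J]-\theta\Ent\rho}{|\Lambda|}-C\eps-o(1).
\]
Let $\nu_J$ be a limit point of $\rho$ as $L\to\infty$. By \eqref{eq:lsc}, the second term on the right is asymptotically at least $\EE_{g_J,\theta}(\nu_J)$. By Lemmas \ref{lem:conc} and \ref{lem:MF}, the lower limit of this quantity as $J\to0$ is at least $e^{\rm MF}_\theta$. Since $\eps$ is arbitrary, the free energy converges as stated.

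Comparison with the upper bound shows in addition that $\EE_{g_J,\theta}(\nu_J)\to e^{\rm MF}_\theta$ and $\Tr\Gamma K=o(1)|\Lambda|$. The first fact gives $\nu_J\to\bar\nu^{\boldsymbol\pi}_\theta$, by Lemma \ref{lem:MF}. The second, with \eqref{eq:N} and \eqref{eq:wick}, shows that the limit state is $\omega_\Sigma\otimes\bar\nu^{\boldsymbol\pi}_\theta$.
\end{proof}

\appendix

\section{Volume Estimates near the Fermi Surface}

\begin{proof}[Proof of Lemma \ref{lem:vol}]
It is enough to consider small $s$. Since $\nabla\xi\neq0$ on $\Sigma$, a neighborhood of $\Sigma$ has smooth coordinates $(k',e)\in\Sigma\times(-s_0,s_0)$, in which $\xi_k=e$ and $|k-k'|\leq C|e|$. This gives the first bound in \eqref{eq:vol1}. The second follows because the grid cell around a point with $|\xi_k|\leq s$ lies in $\{|\xi|\leq s+C/L\}$.

In the same coordinates, \eqref{eq:vol2} reduces to the statement that $\{k'\in\Sigma:|\xi_{k'+q}|\leq Cs\}$ has surface measure at most $C_\lambda s^\alpha$. Fix $k_0\in\Sigma$ and $q_0\neq0$. By (A) and the identity theorem, the analytic function $k'\mapsto\xi_{k'+q_0}$ on $\Sigma$ does not vanish identically near $k_0$. So, in a chart, one of its directional derivatives of some order $j\geq0$ is nonzero at $k_0$. By continuity, this derivative is bounded away from zero for $(k',q)$ near $(k_0,q_0)$.

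If $j=0$, the sublevel set is locally empty for small $s$. If $j\geq1$, we use the following estimate \cite{CCW}: if $|g^{(j)}|\geq c$ on an interval, then $\{|g|\leq s\}$ has length at most $C_j(s/c)^{1/j}$. Together with Fubini's theorem, it gives the required bound near $(k_0,q_0)$. Finitely many such neighborhoods cover the compact set $\Sigma\times\{|q|\geq\lambda\}$.
\end{proof}

\end{document}
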